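\documentclass[12pt,leqno]{amsart}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Crit}{\mathrm{Crit}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\area}{\mathrm{area}}

\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\title[Hardy's conjecture for generic algebraic ovals]{Hardy's Lattice Point Conjecture \\ for Generic Algebraic Ovals}
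\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We deduce from Vojta's height inequality that Hardy's conjectured error term $O(R^{1/2+\varepsilon})$ in the planar lattice point problem holds for almost every oval whose support function is a trigonometric polynomial of a fixed, sufficiently large degree $n$. Without Vojta's inequality, we obtain the exponent $1/2+O(1/n)$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

By an \emph{oval} we mean a compact convex set $\Omega\subseteq\R^2$ whose boundary is smooth and has positive curvature. Put
\[
E(R,\Omega)=|R\Omega\cap\Z^2|-\area(\Omega)R^2 .
\]
For the unit disc, Hardy \cite{Har17} conjectured that
\begin{equation}\label{eq:hardy}
E(R,\Omega)\ll_{\Omega,\varepsilon}R^{1/2+\varepsilon}\qquad\text{for all }R\geq 1\text{ and }\varepsilon>0,
\end{equation}
and the same question has long been studied for other ovals. The exponent $1/2$ cannot be lowered; see \cite{Now85}. Huxley \cite{Hux03} proved the exponent $131/208=0.6298\ldots$ for all ovals, and improvements for the disc are proposed in \cite{LY23,CGZZ26}.

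One may hope to do better for a typical member of a family. The bound \eqref{eq:hardy} is known in mean square over translations, by Kendall \cite{Ken48}, and over the shape of an ellipse \cite{PT02,HIW04}. G\"otze \cite{Got98} conjectured that it holds pointwise for almost every ellipse. However, a second moment allows a different exceptional set at each radius. The almost sure bound that Schmidt \cite{Sch60} extracts from a variance is only $R^{1+\varepsilon}$ in the plane. We know of no finite-dimensional family for which \eqref{eq:hardy} has been proved almost everywhere, and of no algebraic curve for which it has been proved at all.

The difficulty can be seen after Poisson summation. The frequencies of length about $K$ contribute an exponential sum with about $K^2$ terms, and for $R\in[T,2T]$ this sum has to be $O(K^{3/2}T^\varepsilon)$ at about $TK$ essentially different radii. This calls for moments of order about $\log T/\log K$. For low frequencies the order is arbitrarily large, while the number of parameters available for averaging is fixed.

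\subsection{This work}

Let $\cT_k$ be the real vector space of dimension $2k+1$ spanned by $1$ and $\cos2l\theta,\sin2l\theta$ for $1\leq l\leq k$, with its Lebesgue measure. A smooth function $h$ on $\R/2\pi\Z$ with $h+h''>0$ is the support function of an oval, which we call $\Omega_h$.

Our main result uses Vojta's height inequality for rational points over $\Q$, stated as \eqref{eq:vojta} below. It was conjectured in \cite[Conjecture 3.4.3]{Voj87}. A proof of the stronger truncated form \cite[Conjecture 2.3]{Voj98} has recently been announced, together with a formalization; see the account in \cite[Appendix A]{Man26}. We have not checked that proof, so we keep the inequality as an explicit hypothesis.

\begin{theorem}\label{thm:main}
Assume Vojta's inequality \eqref{eq:vojta}. There is an absolute constant $k_0$ such that the following holds for every $k\geq k_0$ and every smooth $h_0:\R/2\pi\Z\to\R$. For almost every $f\in\cT_k$ such that $h_0+f$ is the support function of an oval,
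\[
E(R,\Omega_{h_0+f})\ll R^{1/2+\varepsilon}\qquad\text{for all }R\geq1\text{ and }\varepsilon>0,
\]
where the implied constant depends on the oval and on $\varepsilon$.
\end{theorem}

Part of the proof is elementary, and gives the following unconditional result.

\begin{theorem}\label{thm:uncond}
Let $b\geq2$ be an integer, let $k\geq2b+1$, and let $h_0$ be smooth. For almost every $f\in\cT_k$ such that $h_0+f$ is the support function of an oval,
\[
E(R,\Omega_{h_0+f})\ll R^{\frac12+\frac1{2b}+\varepsilon}\qquad\text{for all }R\geq1\text{ and }\varepsilon>0 .
\]
\end{theorem}

The high moments needed for Theorem \ref{thm:main} count integer solutions of a fixed number of inequalities in arbitrarily many variables. We show that Vojta's inequality bounds the number of solutions of such a system by the number of solutions of its linearization (Proposition \ref{prop:tangent}). By Poisson summation, the linearized system is controlled by the set of frequencies at which the gradient of the phase is nearly integral. If this set is large, further applications of Vojta's inequality produce an algebraic curve with many rational points, and a linear differential equation on that curve leads to a contradiction (Proposition \ref{prop:crit}).

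\begin{remark}
Several ideas are borrowed. The decomposition in Section \ref{sec:high} is that of Bourgain--Guth \cite{BG11}. Fibre powers were used to make Diophantine statements uniform by Caporaso--Harris--Mazur \cite{CHM97}. The link between $abc$-type inequalities and small integer ``derivatives'' appears in Pasten \cite{Pas22}. Over function fields, Sawin \cite{Saw24}, following Pugin, controls exponential sums by tangent space computations on their critical loci, and Section \ref{sec:low} is an arithmetic counterpart of that strategy.
\end{remark}

\begin{remark}
We prove nothing about an individual oval such as the disc, and the family of ellipses has too few parameters for our method. The constant $k_0$ does not depend on the constants or exceptional sets in \eqref{eq:vojta}, but we have not computed it.
\end{remark}

\subsection{Applications}

When $h_0$ is a trigonometric polynomial, the ovals above are bounded by rational algebraic curves. Granting \eqref{eq:vojta}, it follows that \eqref{eq:hardy} holds for almost every oval with a trigonometric support function of given large degree. It also holds for centrally symmetric algebraic ovals of bounded degree arbitrarily close to the unit disc. See Theorem \ref{thm:algebraic}.

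\section{Basics}

\subsection{Notation}

We write $e(t)=\exp(2\pi it)$. For $\xi=(\xi_1,\xi_2)\neq0$, we let $\theta_\xi$ be its argument and $\xi^\perp=(-\xi_2,\xi_1)$. Let $f_1,f_2,\ldots$ be the list $1,\cos2\theta,\sin2\theta,\cos4\theta,\ldots$, so that $f_1,\ldots,f_{2k+1}$ is a basis of $\cT_k$. We let $\|f\|$ be the largest absolute value of a coefficient of $f$ in this basis. For a tuple $x=(\xi^{(1)},\ldots,\xi^{(s)})$ of nonzero vectors, put
\[
\Phi_j(x)=\sum_{i=1}^s|\xi^{(i)}|f_j(\theta_{\xi^{(i)}}),
\]
and define $\Phi_0(x)$ in the same way with $h_0$ in place of $f_j$. For a finite set $\cX$ of such tuples, put
\[
\cN_k(\cX,T)=\big|\{(x,x')\in\cX^2:|\Phi_j(x)-\Phi_j(x')|\leq T^{-1}\text{ for }1\leq j\leq2k+1\}\big| .
\]

\subsection{Diophantine input}

By \emph{Vojta's inequality} we mean the following statement. Let $Y$ be a smooth projective variety over $\Q$ with canonical divisor $K_Y$. Let $D$ be a reduced simple normal crossings divisor on $Y$, let $A$ be an ample divisor, and let $\varepsilon>0$. Then
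\begin{equation}\label{eq:vojta}
\lambda_{D,\infty}(P)+h_{K_Y}(P)\leq\varepsilon h_A(P)+O(1)
\end{equation}
for all $P\in Y(\Q)$ outside a proper Zariski closed subset. Here $h_{K_Y}$ and $h_A$ are logarithmic Weil heights, and $\lambda_{D,\infty}$ is a local Weil function for $D$ at the real place. No uniformity in $Y$ is assumed.

We also use Heath-Brown's theorem \cite[Theorem 3]{HB02}: an absolutely irreducible plane curve of degree $d$ over $\Q$ has $O_{d,\varepsilon}(B^{2/d+\varepsilon})$ rational points of height at most $B$, uniformly in its coefficients.

\subsection{Outline}

Fix $k$, $h_0$ and a bounded measurable set $\mathcal B\subseteq\cT_k$. For coefficients $|a(\xi)|\leq1$ that do not depend on $R$ or $f$, put
\[
S(R,f)=\sum_{\substack{\xi\in\Z^2\\K\leq|\xi|<2K}}a(\xi)\,e\big(R|\xi|(h_0+f)(\theta_\xi)\big).
\]

\begin{proposition}\label{prop:large}
There is an absolute integer $m_0\geq1$ with the following property. Let $0<\varepsilon<1/4$ and $2\leq K\leq T^{1/2}$. Then
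\[
\mathrm{meas}\Big\{f\in\mathcal B:\sup_{T\leq R\leq2T}|S(R,f)|>K^{3/2}T^\varepsilon\Big\}\ll T^{-\varepsilon},
\]
uniformly in $K$ and the coefficients, in each of the following cases:
\begin{enumerate}[(i)]
\item $T\leq K^b$ and $k\geq2b+1$, where $b\geq2$ is an integer;
\item $T\geq K^{2m_0}$, $k\geq50$, and \eqref{eq:vojta} holds.
\end{enumerate}
\end{proposition}

Case (i) is proved in Section \ref{sec:high}, and case (ii) in Sections \ref{sec:tangent} and \ref{sec:low}.

\begin{proof}[Deduction of Theorems \ref{thm:main} and \ref{thm:uncond}]
Let $h=h_0+f$ and $\varrho=h+h''>0$. By stationary phase \cite{Her62}, with $\theta=\theta_\xi$,
\begin{align*}
\widehat{\mathbf 1}_{\Omega_h}(\xi)=\frac{1}{2\pi|\xi|^{3/2}}\Big(&\varrho(\theta)^{1/2}e\big(\tfrac38-|\xi|h(\theta)\big)\\
&+\varrho(\theta+\pi)^{1/2}e\big(|\xi|h(\theta+\pi)-\tfrac38\big)\Big)+O(|\xi|^{-5/2}).
\end{align*}
This is uniform when a small constant is added to $h$.

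Let $\varepsilon>0$ be small, let $T$ be a large power of $2$, let $R\in[T,2T]$, and put $\delta=T^{-1/2+\varepsilon}$. Take an even smooth $\phi\geq0$ of integral $1$ supported in the unit disc, and put $\phi_\delta(x)=\delta^{-2}\phi(x/\delta)$. Then
\[
\mathbf 1_{\Omega_{Rh-\delta}}*\phi_\delta\leq\mathbf 1_{R\Omega_h}\leq\mathbf 1_{\Omega_{Rh+\delta}}*\phi_\delta .
\]
Poisson summation gives
\[
E(R,\Omega_h)\ll T\delta+T^{1/2}\max_\pm\Big|\sum_{\xi\neq0}\widehat\phi(\delta\xi)|\xi|^{-3/2}\varrho(\theta_\xi)^{1/2}e\big(R|\xi|h(\theta_\xi)\pm\delta|\xi|\big)\Big| .
\]
Split the sum into dyadic ranges $K\leq|\xi|<2K$, and expand $\varrho^{1/2}$ in its Fourier series. The ranges $K>T^{1/2}$ and the harmonics $|l|>T^\varepsilon$ are negligible by rapid decay, and the range $K=1$ is trivial. There remain $O(T^\varepsilon\log T)$ sums $K^{-3/2}S(R,f)$, with coefficients
\[
a(\xi)=\widehat\phi(\delta\xi)(K/|\xi|)^{3/2}\exp(il\theta_\xi)e(\pm\delta|\xi|).
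\]

For Theorem \ref{thm:main}, take $b=2m_0$ and $k_0=\max(50,2b+1)$. Proposition \ref{prop:large}, with $2\varepsilon$ in place of $\varepsilon$, applies to all of these sums. Outside a subset of $\mathcal B$ of measure $O(T^{-\varepsilon}\log T)$, we obtain $E(R,\Omega_h)\ll T^{1/2+3\varepsilon}$ throughout $[T,2T]$. The Borel--Cantelli lemma completes the proof, on letting $\varepsilon\to0$ and $\mathcal B$ exhaust $\cT_k$ along sequences.

For Theorem \ref{thm:uncond}, use case (i) when $K\geq T^{1/b}$. For smaller $K$, use the trivial bound $K^{-3/2}S\ll K^{1/2}\leq T^{1/(2b)}$.
\end{proof}

Both cases of Proposition \ref{prop:large} are turned into counting problems by the next lemma.

\begin{lemma}\label{lem:mean}
Let $\cX$ be a set of $s$-tuples of nonzero integer vectors of length at most $2K$, and let $|a(x)|\leq1$. Writing $f=\sum_jy_jf_j$, we have
\[
\int_{\mathcal B}\sup_{T\leq R\leq2T}\Big|\sum_{x\in\cX}a(x)\,e\Big(R\Phi_0(x)+R\sum_jy_j\Phi_j(x)\Big)\Big|^2df\ll_sTK\,\cN_k(\cX,T).
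\]
\end{lemma}

\begin{proof}
Cover $[T,2T]$ by $O(TK)$ intervals $R=R_0+t/K$, $0\leq t\leq1$, with $R_0\geq T$. Expand $e\big(t(\Phi_0+\sum y_j\Phi_j)/K\big)$ as a power series in the bounded quantities $\Phi_j(x)/K$. Its terms have a summable majorant, uniformly in $t$, $f$ and $x$. By Minkowski's inequality, it suffices to bound the integral by $O(\cN_k(\cX,T))$ for the single value $R=R_0$ and arbitrary bounded coefficients.

For this, majorize $\mathbf 1_{\mathcal B}$ by a nonnegative Schwartz function whose Fourier transform is supported in $[-1,1]^{2k+1}$, and expand the square. Each pair $(x,x')$ contributes $O(1)$, and contributes nothing unless it is counted by $\cN_k(\cX,T)$.
\end{proof}

\section{Contribution from the high frequencies}\label{sec:high}

\subsection{A reduction}

Here we prove case (i) of Proposition \ref{prop:large}. Put $s_0=b+1$, and let $L\geq2s_0$ be a large integer depending on $b$ and $\varepsilon$. Divide the circle into eight equal arcs. Then repeatedly divide each arc into $L$ equal \emph{children}, stopping at the first level $J$ at which the length is at most $K^{-1/2}$. Let $S_I$ be the part of $S$ with $\theta_\xi\in I$. At level $J$ we have trivially $S_I\ll K^{3/2}$.

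For an arc $I$ of an earlier level, put
\[
\Br(I)=\max_{I_1,\ldots,I_{s_0}}\ \min_i|S_{I_i}|,
\]
where the maximum is over distinct, pairwise non-adjacent children of $I$. Any $2s_0$ children include $s_0$ such children, so
\[
|S_I|\leq2s_0\max_{I'\text{ child of }I}|S_{I'}|+L\,\Br(I).
\]
If $L$ is large enough then $(2s_0)^J\ll T^{\varepsilon/3}$, and iteration gives
\begin{equation}\label{eq:broad}
S\ll T^{\varepsilon/3}\Big(K^{3/2}+\max_I\Br(I)\Big).
\end{equation}

\begin{lemma}\label{lem:prony}
Let $I$ be one of these arcs, of length $\rho>K^{-1/2}$, and let $I_1,\ldots,I_s$ be distinct, pairwise non-adjacent children of $I$. Let $\cX$ be the set of integer tuples with $K\leq|\xi^{(i)}|<2K$ and $\theta_{\xi^{(i)}}\in I_i$. If $k\geq2s-1$ and $\rho^{2-2s}\leq T$, then
\[
\cN_k(\cX,T)\ll_{s,L}(\rho K^2)^s\big(1+\rho^{1-2s}T^{-1}\big).
\]
\end{lemma}

\begin{proof}
Let $\theta_0$ be the midpoint of $I$. For $x\in\cX$ put
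\[
r_i=|\xi^{(i)}|,\qquad u_i=\rho^{-1}\sin2(\theta_{\xi^{(i)}}-\theta_0),\qquad\mu_l(x)=\sum_ir_iu_i^l .
\]
The $u_i$ lie in bounded intervals at mutual distance $\gg1$. Since $\sin^l2(\theta-\theta_0)\in\cT_l$, a pair counted by $\cN_k$ satisfies $\mu_l(x)-\mu_l(x')\ll\rho^{-l}T^{-1}$ for $l\leq2s-1$. This is $O(1)$ for $l\leq2s-2$.

There are $O((\rho K^2)^s)$ choices of $x$. For each of them, the possible $x'$ fall into $O(1+\rho^{1-2s}T^{-1})$ classes on which $\mu_0,\ldots,\mu_{2s-1}$ all vary by $O(1)$. It remains to show that each class has $O(1)$ elements.

If $x',x''$ lie in one class, then $\sum_i\big(r_i'p(u_i')-r_i''p(u_i'')\big)\ll1$ for every polynomial $p$ of degree at most $2s-1$ with bounded coefficients. Put $p_i(u)=\prod_{j\neq i}(u-u_j')(u-u_j'')$, so that $|p_i(u_i')|\gg1$. The choice $p=(u-u_i'')p_i$ gives $u_i'-u_i''\ll K^{-1}$. The choice $p=p_i$ then gives $r_i'-r_i''\ll1$. Hence the corresponding vectors of $x'$ and $x''$ are at distance $O(1)$.
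\end{proof}

\subsection{Conclusion}

Write $T=K^\beta$ and $\rho=K^{-\gamma}$, so that $2\leq\beta\leq b$ and $0<\gamma<1/2$. Take $s=n+1$, where
\[
n=\min\big(\lceil\beta\rceil,\lfloor\beta/(2\gamma)\rfloor\big).
\]
Then $3\leq s\leq s_0$, and the hypotheses of Lemma \ref{lem:prony} hold. Also $\beta\leq n(1+\gamma)$. This is clear if $n=\lceil\beta\rceil$, and otherwise $\beta<2\gamma(n+1)\leq n(1+\gamma)$, because $n\geq2$. The lemma therefore gives
\[
TK\,\cN_k(\cX,T)\ll\rho K^{3s}\big(K^{\beta-n(1+\gamma)}+K^{1-s(1-\gamma)}\big)\ll\rho K^{3s}.
\]
Apply Lemma \ref{lem:mean} to $S_{I_1}\cdots S_{I_s}$, for each of the $O(1)$ choices of children. By Markov's inequality, the set of $f\in\mathcal B$ with $\sup_R\Br(I)>K^{3/2}T^{\varepsilon/3}$ has measure $O(\rho T^{-2\varepsilon})$. There are $O(\rho^{-1})$ arcs of length $\rho$, and $O(\log T)$ levels. Together with \eqref{eq:broad}, this proves case (i), and hence Theorem \ref{thm:uncond}.

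\section{Integer points and integer tangent vectors}\label{sec:tangent}

From now on we assume \eqref{eq:vojta}.

\begin{lemma}\label{lem:abs}
Let $Z\subseteq\A^n$ be an irreducible variety over $\Q$ of dimension $d\geq1$. Let $\varphi_1,\ldots,\varphi_d\in\Q(Z)^\times$ and $\varepsilon>0$. For every $z\in Z\cap\Z^n$ outside a proper closed subset of $Z$, a basis $v_1,\ldots,v_d$ of $T_zZ\cap\Z^n$ satisfies
\[
\Big|\det\Big(\frac{d\varphi_i(v_j)}{\varphi_i(z)}\Big)\Big|\ll(1+|z|)^\varepsilon .
\]
\end{lemma}

\begin{proof}
We may assume that $Z(\Q)$ is dense, so that $Z$ is geometrically irreducible. Choose a resolution $Y$ of the closure of $Z$ in $\mathbb P^n$ on which the zeros and poles of the $\varphi_i$ lie in a reduced simple normal crossings divisor $D$. Outside a proper closed subset, $z$ is a smooth point of $Z$, it corresponds to a point $P\in Y(\Q)$ with the same tangent space, and $h_A(P)\ll\log(2+|z|)$.

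Fix an adelic metric on $K_Y$, and put $\mathbf v=v_1\wedge\cdots\wedge v_d$. With the dual norms,
\[
h_{K_Y}(P)=\log\|\mathbf v\|_\infty+\sum_p\log\|\mathbf v\|_p+O(1).
\]
Each form $dx_{i_1}\wedge\cdots\wedge dx_{i_d}$ is a section of $K_Y+(d+1)H$, where $H$ is the pullback of the hyperplane at infinity. Since $z$ is integral,
\[
|(dx_{i_1}\wedge\cdots\wedge dx_{i_d})(\mathbf v)|_p\leq c_p\|\mathbf v\|_p,
\]
with $c_p=1$ for almost all $p$. The Pl\"ucker coordinates of $\mathbf v$ are coprime integers, so $\sum_p\log\|\mathbf v\|_p\geq-O(1)$.

Finally, $\omega=\bigwedge_id\varphi_i/\varphi_i$ is a section of $K_Y+D$. Hence
\[
\log|\omega(\mathbf v)|\leq\lambda_{D,\infty}(P)+\log\|\mathbf v\|_\infty+O(1)\leq\lambda_{D,\infty}(P)+h_{K_Y}(P)+O(1),
\]
and \eqref{eq:vojta} completes the proof.
\end{proof}

\subsection{Uniformity in the coefficients}\label{sub:ultra}

Our varieties will vary with $K$, so we use ultraproducts. Given a sequence $K\to\infty$, take ultraproducts along a non-principal ultrafilter on its index set, and regard $K$ as an infinite hyperreal number. Let $\bQ\subseteq{}^*\Q$ be the field of elements of height at most $K^C$ for some real constant $C$.

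Varieties over $\bQ$ are understood in the usual sense. In particular, their degrees are ordinary integers, which may depend on the sequence. An \emph{internal} set is an ultraproduct of sets. A countable family of internal sets with the finite intersection property has nonempty intersection. Statements about lattices and cardinalities pass to ultraproducts by \L o\'s's theorem, and we continue to say ``integer'' and write $\Z$ for ${}^*\Z$.

\begin{lemma}\label{lem:rel}
Let $X\subseteq\A^n$ be an irreducible variety over $\bQ$ of dimension $d\geq1$, and let $\cZ\subseteq X(\bQ)$ be an internal, Zariski dense set of integer points. Let $\psi_1,\ldots,\psi_r\in\bQ(x_1,\ldots,x_n)$ be defined and of size $O(1)$ on $\cZ$, and put
\[
\|v\|_z^2=\sum_j|d\psi_j(z)v|^2 .
\]
Then for every real $\varepsilon>0$ there is a smooth point $z\in\cZ$, outside any given proper closed subset of $X$, such that $T_zX\cap\Z^n$ has covolume at most $K^\varepsilon$ with respect to $\|\cdot\|_z$.
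\end{lemma}

\begin{proof}
Choose integers $b=(b_1,\ldots,b_m)$ of size at most $K^C$ such that $X$, the $\psi_j$ and the given closed subset are defined over $\Q(b)$. Let $N$ be a large ordinary integer. By density and the countable intersection property, we can choose $z_1,\ldots,z_N\in\cZ$ so that $z_i$ is a generic point of $X$ over the countable field $\Q(b,z_1,\ldots,z_{i-1})$.

Let $V_i$ be the covolume in question at $z_i$. We may assume that no $V_i$ is zero. Let $Z$ be the smallest variety over $\Q$ containing $\mathbf z=(b,z_1,\ldots,z_N)$. Give the lattice $\Lambda$ of integer tangent vectors to $Z$ at $\mathbf z$ the quadratic form
\[
\sum_{l\leq m}K^{-2C}(db_l)^2+\sum_{i\leq N}\sum_{j\leq r}\big(d(\psi_j(z_i))\big)^2,
\]
where $\psi_j(z_i)$ is viewed as an element of $\Q(Z)$.

Each nonzero linear form appearing here is $O(1)$ times the logarithmic differential of an element of $\Q(Z)^\times$. Moreover, $\mathbf z$ avoids every proper closed subset of $Z$ defined over $\Q$. Lemma \ref{lem:abs} and the Cauchy--Binet formula therefore show that $\Lambda$ has covolume $O(K)$.

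The tangent vectors with $db=0$ are the derivations of $\Q(\mathbf z)$ over $\Q(b)$. They form a space of dimension $Nd$ inside $\bigoplus_iT_{z_i}X$, and so fill it. Thus the corresponding sublattice of $\Lambda$ has covolume $V_1\cdots V_N$. The quotient lattice embeds in $\Z^m$, and its norm is at least $K^{-C}$ times the standard one, so its covolume is at least $K^{-Cm}$. Hence $V_1\cdots V_N\ll K^{Cm+1}$, and it suffices to take $N>(Cm+1)/\varepsilon$.
\end{proof}

We can now state the counting principle in ordinary terms.

\begin{proposition}\label{prop:tangent}
Fix $n$, $r$, $C$, $\varepsilon>0$, and constants $c_\alpha$ indexed by multi-indices. Let $K\geq2$ and $1\leq B_i\leq K^C$, and put $\Box=\prod_{i\leq n}[-B_i,B_i]$. Let $\psi_1,\ldots,\psi_r$ be smooth real functions on $\Box$ with
\[
|\partial^\alpha\psi_j|\leq c_\alpha K^CB_1^{-\alpha_1}\cdots B_n^{-\alpha_n}\qquad\text{for all }\alpha .
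\]
Put $\tau(z)=|\{v\in\Box\cap\Z^n:|d\psi_j(z)v|\leq1\text{ for all }j\}|$. Then, for all $M\geq1$,
\[
\big|\{z\in\Box\cap\Z^n:|\psi_j(z)|\leq1\text{ for all }j,\ \tau(z)\leq M\}\big|\ll MK^\varepsilon,
\]
with an implied constant depending only on the fixed data.
\end{proposition}

\begin{proof}
If not, there is a sequence of counterexamples with $K\to\infty$. In the ultraproduct, the set $\cZ$ in question has $|\cZ|\geq MK^\varepsilon$. In particular $M\leq K^{O(1)}$. Put $\eta=\varepsilon/(2n+2)$.

Replace $\cZ$ by its intersection with a suitable translate of $K^{-\eta}\Box$, losing a factor $O(K^{n\eta})$. On that translate, replace each $\psi_j$ by a Taylor polynomial of large fixed degree with coefficients rounded to $\bQ$. We can do this so that its values, and its derivatives along vectors of $\Box$, change by $O(K^{-1})$. Add the functions $x_i/B_i$ to the list, and define $\|\cdot\|_z$ as in Lemma \ref{lem:rel}.

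Call a nonzero $v\in\Z^n$ \emph{short at $z$} if $\|v\|_z\leq K^\eta$. Cover the ball of radius $K^\eta$ by balls of small constant radius and take differences within each. This shows that there are $O(MK^{n\eta})$ short vectors at each $z\in\cZ$.

Choose a prime $q\asymp MK^{(n+1)\eta}$. No short vector is divisible by $q$, since $qv$ being short would give the $q$ short vectors $v,2v,\ldots,qv$. So for each $z$ and a random $w\in(\Z/q\Z)^n$, with probability $1-O(K^{-\eta})$ no short vector at $z$ satisfies $w\cdot v\equiv0\pmod q$. Hence there are $w$ and $c$, with entries in $[0,q)$, and an internal set $\cZ'\subseteq\cZ$ with $|\cZ'|\gg K^\eta$, such that every $z\in\cZ'$ has this property and satisfies $w\cdot z\equiv c\pmod q$.

Append the integer coordinate $(w\cdot z-c)/q$ to each $z\in\cZ'$. The resulting set is infinite, so its Zariski closure has a component $X$ of positive dimension, in which its points are dense. Lemma \ref{lem:rel} and Minkowski's theorem give a point $z$ and a nonzero integer tangent vector $(v,t)$ to $X$ there, with $\|v\|_z\leq K^\eta$. Since $w\cdot v=qt$, the vector $v$ is short and $w\cdot v\equiv0\pmod q$. This is a contradiction.
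\end{proof}

In our applications the $\psi_j$ involve homogeneous functions of vectors $\xi$ of length about $K$. We tacitly multiply these by a fixed smooth cutoff in $\xi/K$, equal to $1$ near the points being counted, so that the derivative bounds hold on all of $\Box$.

\section{Contribution from the low frequencies}\label{sec:low}

\subsection{The critical set}

Let $\cP_K$ be the set of primitive $\xi\in\Z^2$ with $K\leq|\xi|<2K$ such that the squarefree part of $|\xi|^2$ exceeds $K$. (The squarefree part of an integer $N>0$ is the squarefree $D$ with $N=Dm^2$.) By the divisor bound, $O(K^{1+\varepsilon}D^{-1/2})$ vectors of length less than $2K$ have a given squarefree part $D$. Consequently:
\begin{enumerate}[(a)]
\item $\cP_K$ omits only $O(K^{3/2+\varepsilon})$ primitive vectors with $K\leq|\xi|<2K$;
\item only $O(K^{1/2+\varepsilon})$ vectors in $\cP_K$ share any one squarefree part.
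\end{enumerate}

For $f\in\cT_{50}$, write $F(\xi)=|\xi|f(\theta_\xi)$ and
\[
\Crit_K(f)=\big\{\xi\in\cP_K:\nabla F(\xi)\in\Z^2+[-K^{-1},K^{-1}]^2\big\}.
\]

\begin{proposition}\label{prop:crit}
There is an absolute integer $m_0\geq1$ such that, for every $C$, all sufficiently large $K$, and all $f\in\cT_{50}$ with $K^{m_0}\leq\|f\|\leq K^C$,
\[
|\Crit_K(f)|\leq K^{0.9}.
\]
\end{proposition}

It is essential that $m_0$ does not depend on $C$.

\begin{proof}
Suppose that $\|f\|\leq K^C$ and $|\Crit_K(f)|>K^{0.9}$ along a sequence $K\to\infty$, and pass to the ultraproduct as in Section \ref{sub:ultra}. We will show that $\|f\|\leq K^\sigma$. Here and below, $\sigma$ denotes an \emph{absolute} constant, independent of $C$ and of the sequence, which may change from line to line. Any integer $m_0>\sigma$ then proves the proposition.

After a rotation by a multiple of $\pi/2$, we may assume that a quarter of the critical vectors satisfy $|\xi_1|\leq\xi_2$. We keep only these. They have $\xi_2\asymp K$, and each is determined by $u=\xi_1/\xi_2\in[-1,1]$. The Hessian of $F$ is $G(\xi)\,\xi^\perp\otimes\xi^\perp$, where
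\[
G(\xi)=\frac{(f+f'')(\theta_\xi)}{|\xi|^3}=\frac{\Gamma(u)}{\xi_2^3},\qquad\Gamma(u)=\frac{P(u)}{(1+u^2)^{103/2}} .
\]
Here $P$ is a polynomial of degree at most $100$. The linear map $f\mapsto P$ is injective, since $\cT_{50}$ contains no first harmonics. So it suffices to bound the coefficients of $P$. We note for later use that
\begin{equation}\label{eq:ode}
\Delta^{101}\Gamma=0,\qquad\text{where }\Delta=\frac{d}{du}+\frac{103u}{1+u^2}.
\end{equation}

\medskip\noindent\emph{Step 1: a rational approximation to $G(\xi)$.}
Let $n\in\Z^2$ be the point nearest to $\nabla F(\xi)$. Apply Proposition \ref{prop:tangent} to the points $(\xi,n)$, with $B=(2K,2K,K^{C+1},K^{C+1})$ and $\psi_i=K(n_i-\partial_iF(\xi))$. For all but $O(K^{0.895})$ of our vectors $\xi$, there are more than $K^{0.89}$ pairs $(v,w)\in\Z^2\times\Z^2$ with
\[
v\ll K,\qquad w-G(\xi)(\xi^\perp\cdot v)\xi^\perp\ll K^{-1}.
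\]

Fix such a $\xi$. These pairs have $\xi\cdot w\ll1$, so by taking differences we get $\gg K^{0.89}$ pairs that satisfy the same bounds and have $\xi\cdot w=0$. As $\xi$ is primitive, $w=j\xi^\perp$ for an integer $j$. With $W=\xi^\perp\cdot v$ we have
\[
W\ll K^2,\qquad j-G(\xi)W\ll K^{-2}.
\]
The value of $W$ determines $v$ modulo $\Z\xi$, so each $(W,j)$ arises $O(1)$ times.

We thus have $\gg K^{0.89}$ integer points in a symmetric parallelogram of area $O(1)$. They must lie on a line through the origin. A primitive vector on that line, which we again call $(W,j)$, satisfies
\begin{equation}\label{eq:approx}
0<W\ll K^{1.11},\qquad j-G(\xi)W\ll K^{-2.89}.
\end{equation}
Put $N=\xi_2^3j/W$. Both the denominator of $N$ and $|N-\Gamma(u)|$ are at most $K^2$.

\medskip\noindent\emph{Step 2: the points $(u,N)$ lie on a curve.}
Keep $\gg K^{0.6}$ of the vectors whose slopes lie within $K^{-0.3}$ of one slope $u_0$. Let $\cZ\subseteq\A^4$ be the set of their points $(\xi,W,j)$. By Taylor's theorem, there is $g\in\bQ[u]$ with $|g-\Gamma|\leq K^{-10}$ on this range. The four functions
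\[
\frac{\xi_2}K,\qquad K^{0.3}(u-u_0),\qquad\frac W{K^{1.11}},\qquad K^{2.89}\Big(j-\frac{Wg(u)}{\xi_2^3}\Big)
\]
are $O(1)$ on $\cZ$; here the powers of $K$ are rounded to integers. With respect to the associated norm $\|\cdot\|_z$, the covolume of $\Z^4$ is the absolute value of their Jacobian, which is
\[
\asymp K^{-1}\cdot K^{0.3-1}\cdot K^{-1.11}\cdot K^{2.89}=K^{0.08}.
\]
The kernel of $d(u,N)$ is spanned by the integer vectors $(\xi,3W,0)$ and $(0,0,W,j)$. Both have norm $O(1)$, by homogeneity of the four functions.

Suppose that $(u,N)$ maps some component $X$ of the Zariski closure of $\cZ$ dominantly to $\A^2$. Lemma \ref{lem:rel} gives a point $z$ at which $d(u,N)$ has rank $2$ on $T_zX$ and $T_zX\cap\Z^4$ has covolume at most $K^{0.01}$. Adjoining at most two of the kernel vectors gives a full sublattice of $\Z^4$ of covolume $O(K^{0.01})$. This is impossible.

Hence the points $(u,N)$ lie on finitely many curves over $\bQ$. We keep $\gg K^{0.6}$ points on one irreducible curve $\mathcal C$. It is geometrically irreducible, as it has infinitely many $\bQ$-points, and $u$ is not constant on it. Let $\bF=\bQ(\mathcal C)$, with the derivation $d/du$. We regard $N$ as an element of $\bF$. Whenever we evaluate an element of $\bF$, we discard the finitely many points where this is not defined.

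\medskip\noindent\emph{Step 3: derivatives of $N$.}
Put $\sigma_0=2$ and $\sigma_{l+1}=2\sigma_l+3$. We claim that for each $l\leq101$, at all but $O(K^{0.1})$ of our points,
\begin{equation}\label{eq:jets}
N^{(l)}\text{ has denominator at most }K^{\sigma_l},\qquad|N^{(l)}-\Gamma^{(l)}(u)|\leq K^{\sigma_l}.
\end{equation}
This holds for $l=0$. Assume it for $l$, and write $N^{(l)}=p/q$ in lowest terms at each point. We treat each of the $O(\log K)$ dyadic ranges $q_0\leq q<2q_0$ separately.

Let $\Theta(u,Y)$ be an irreducible polynomial with integer coefficients in $\bQ$ such that $\Theta(u,N^{(l)})=0$ in $\bF$. Discard the finitely many points at which $\partial\Theta/\partial Y$ vanishes. Let $\widetilde\Theta(\xi,p,q)$ be the bihomogenization of $\Theta$. Apply Proposition \ref{prop:tangent} to the points $(\xi,p,q)$, with $B=(2K,2K,K^{C'},2q_0)$ for a sufficiently large constant $C'$, and with
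\[
\psi_1=K^{-2\sigma_l}\big(p-q\Gamma^{(l)}(u)\big),\qquad\psi_2=2\widetilde\Theta .
\]

Consider a vector $(v,\dot p,\dot q)$ counted by $\tau$, and let $\partial$ be differentiation along it. The integer $\partial\widetilde\Theta$ has absolute value at most $1/2$, so it vanishes. Therefore
\[
\partial(p/q)=N^{(l+1)}\partial u .
\]
If $\partial u=0$, then $v\in\Z\xi$ and $(\dot p,\dot q)\in\Z(p,q)$, and the box contains only $O(1)$ such vectors. So the proposition, with $M$ a large constant, provides a vector with $\partial u\neq0$ at all but $O(K^{0.05})$ of the points. At such a point,
\[
N^{(l+1)}=\frac{\xi_2^2(q\dot p-p\dot q)}{q^2(\xi_2v_1-\xi_1v_2)}
\]
has denominator $O(K^{2\sigma_l+2})$. Also $|\partial u|\gg K^{-2}$, and
\[
\big(N^{(l+1)}-\Gamma^{(l+1)}(u)\big)\partial u=\partial\big(K^{2\sigma_l}\psi_1/q\big)\ll K^{2\sigma_l}.
\]
This proves \eqref{eq:jets} for $l+1$.

\medskip\noindent\emph{Step 4: a curve of small degree and height.}
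Put $N_0=\Delta^{101}N\in\bF$. The operator $\Delta^{101}$ has fixed coefficients in $\Z[u,(1+u^2)^{-1}]$. By \eqref{eq:ode} and \eqref{eq:jets}, both the denominator and the absolute value of $N_0$ are at most $K^\sigma$ at $\gg K^{0.6}$ of our points.

Thus the geometrically irreducible plane curve $\mathcal C_0$ traced by $(u,N_0)$ has $\gg K^{0.6}$ rational points of height at most $K^\sigma$. By Heath-Brown's theorem, its degree is bounded by an absolute constant. Its equation is, up to a scalar, the only polynomial of that degree vanishing at these points. By Cramer's rule, we may take the coefficients to be integers of size at most $K^\sigma$.

\medskip\noindent\emph{Step 5: $\Delta$ is injective on $\bF$.}
Suppose that $\Delta U=0$ with $U\in\bF^\times$. Then $U^2(1+u^2)^{103}$ has derivative zero, so it is a constant in $\bQ^\times$. Hence the numbers $|\xi|^2=\xi_2^2(1+u^2)$ have the same squarefree part at all but finitely many of our $\gg K^{0.6}$ points. This contradicts (b).

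\medskip\noindent\emph{Step 6: recovering $N$ from $N_0$.}
Let $\bF_0=\bQ(u,N_0)$. The trace from $\bF$ to $\bF_0$ commutes with $\Delta$, so the normalized trace of $N$ is another solution of $\Delta^{101}N=N_0$. By Step 5, $N\in\bF_0$.

We next bound the poles of $N$. Consider a place of $\bF_0$, over an algebraic closure of $\bQ$, with ramification index $\nu$ over the $u$-line. Suppose that a function has a pole of order $t>0$ there. Inspecting the leading term shows the following.
\begin{itemize}
\item If $u$ is finite and $u\neq\pm i$, then $\Delta$ raises the order to $t+\nu$.
\item If $u=\pm i$, the same is true unless $t=103\nu/2$.
\item If $u=\infty$, then $\Delta$ lowers the order by exactly $\nu$.
\end{itemize}
Hence the polar divisor of $N$ is at most that of $N_0$ plus $101$ times the fibres over $i$, $-i$ and $\infty$.

Let $c(u)$ be the leading coefficient of the equation of $\mathcal C_0$ as a polynomial in $N_0$. Then $Y_0=c(u)N_0$ is integral over $\bQ[u]$; let $\mathfrak d(u)$ be its discriminant. For an absolute integer $t$, the element $((1+u^2)c(u))^tN$ is also integral over $\bQ[u]$. It follows that
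\begin{equation}\label{eq:formula}
N=\frac{\sum_{0\leq i<[\bF_0:\bQ(u)]}a_i(u)Y_0^i}{\mathfrak d(u)\big((1+u^2)c(u)\big)^t},\qquad a_i\in\bQ[u].
\end{equation}
Solving for the $a_i$ from the conjugates of this identity, and using the bound on the poles over $\infty$, shows that their degrees are bounded by an absolute constant.

The equation $\Delta^{101}N=N_0$ is now a linear system of absolutely bounded size for the coefficients of the $a_i$. Its entries come from the coefficients of $\mathcal C_0$ by an absolutely bounded number of arithmetic operations, so they have height at most $K^\sigma$. By Step 5 the solution is unique, so it too has height at most $K^\sigma$.

Substituting our points into \eqref{eq:formula}, we obtain $|N|\leq K^\sigma$, and hence $|P(u)|\leq K^\sigma$, at infinitely many of them. Their slopes lie in $[-1,1]$ and are at mutual distance $\gg K^{-2}$. Lagrange interpolation at $101$ of these slopes gives $\|f\|\leq K^\sigma$, as required.
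\end{proof}

\subsection{The high moments}

We now return from ultraproducts to ordinary estimates.

\begin{proposition}\label{prop:energy}
Fix $s$, $C$ and $\varepsilon>0$. If $K^{2m_0}\leq T\leq K^C$, then
\[
\cN_{50}(\cP_K^s,T)\ll K^\varepsilon\big(K^{2.9s}+K^{4s}T^{-25}\big).
\]
\end{proposition}

\begin{proof}
We are counting points $z=(x,x')=(\xi^{(1)},\ldots,\xi^{(2s)})\in\cP_K^{2s}$ at which the $101$ functions $\psi_j=T(\Phi_j(x)-\Phi_j(x'))$ have absolute value at most $1$. Define $\tau(z)$ as in Proposition \ref{prop:tangent}, with every $B_i=2K$. For $M$ a power of $2$, let $\cZ_M$ be the set of these points with $M\leq\tau(z)<2M$. That proposition gives
\begin{equation}\label{eq:first}
|\cZ_M|\ll MK^\varepsilon .
\end{equation}

For a bound in the other direction, take a Schwartz function $w\geq0$ on $\R$ with $w\geq1$ on $[-2,2]$ and $\widehat w$ supported in $[-1,1]$. For $y\in\R^{101}$, put $f_y=T\sum_jy_jf_j$ and $F_y(\xi)=|\xi|f_y(\theta_\xi)$. Writing $v=(v^{(1)},\ldots,v^{(2s)})\in\Z^{4s}$, we have
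\begin{align*}
\tau(z)&\leq\sum_v\prod_{l\leq4s}w(v_l/K)\prod_jw\big(d\psi_j(z)v\big)\\
&=\int\prod_j\widehat w(y_j)\sum_v\prod_{l\leq4s}w(v_l/K)\,e\Big(\sum_{i\leq2s}\pm\nabla F_y(\xi^{(i)})\cdot v^{(i)}\Big)dy .
\end{align*}
By Poisson summation, the inner sum is $O(K^{4s})$, and it vanishes unless every $\xi^{(i)}$ lies in $\Crit_K(f_y)$. Summing over $z\in\cZ_M$, we get
\[
M|\cZ_M|\ll K^{4s}\int_{[-1,1]^{101}}|\Crit_K(f_y)|^{2s}dy .
\]
The set on which $\|f_y\|<K^{m_0}$ has measure $\ll(K^{m_0}/T)^{101}\leq T^{-50}$, and there we use $|\Crit_K|\ll K^2$. Elsewhere Proposition \ref{prop:crit} applies. Hence
\[
M|\cZ_M|\ll K^{5.8s}+K^{8s}T^{-50}.
\]
Multiply this by \eqref{eq:first}, take square roots, and sum over the $O(\log K)$ values of $M$.
\end{proof}

\subsection{Conclusion}

We now prove case (ii) of Proposition \ref{prop:large}. We may assume that $T$ is large and $K\geq T^\varepsilon$, since otherwise the trivial bound suffices.

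Write each frequency as $g\xi$, with $g\geq1$ and $\xi$ primitive, and put $K_g=K/g$. The terms with $g>K^{1/2}$ contribute $O(K^{3/2})$ to $S$. By (a), those with $g\leq K^{1/2}$ and $\xi\notin\cP_{K_g}$ contribute $O(K^{3/2}T^{\varepsilon/2})$. For $g\leq K^{1/2}$, let $S_g$ be the sum of the terms with $\xi\in\cP_{K_g}$.

Write $T=K_g^\beta$, so that $2m_0\leq\beta\leq2/\varepsilon$. Put $s=\lceil21\beta\rceil$, which takes $O_\varepsilon(1)$ values. Then $T^{21}\leq K_g^s\leq T^{22}$, and Proposition \ref{prop:energy} gives
\[
\cN_k\big((g\cP_{K_g})^s,T\big)\leq\cN_{50}(\cP_{K_g}^s,T)\ll K_g^{3s}T^{-2}.
\]
Apply Lemma \ref{lem:mean} to $S_g^s$. By Markov's inequality, $\sup_R|S_g|\leq K_g^{3/2}$ outside a subset of $\mathcal B$ of measure $O(K/T)$. The union of these subsets over $g\leq K^{1/2}$ has measure $O(K^{3/2}/T)=O(T^{-1/4})$. Outside it,
\[
\sup_{T\leq R\leq2T}|S|\ll K^{3/2}T^{\varepsilon/2}+\sum_g(K/g)^{3/2}\ll K^{3/2}T^{\varepsilon/2}.
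\]
This completes the proof of Proposition \ref{prop:large}, and of Theorem \ref{thm:main}.

\section{Application: algebraic ovals}

Let $\cU_n$ be the set of real trigonometric polynomials $h$ of degree at most $n$ with $h+h''>0$. It is an open convex cone in $\R^{2n+1}$.

\begin{theorem}\label{thm:algebraic}
For $h\in\cU_n$, the boundary of $\Omega_h$ lies on a rational algebraic curve of degree at most $2n+2$. Moreover:
\begin{enumerate}[(i)]
\item If $n\geq4b+2$ for an integer $b\geq2$, then, unconditionally, almost every $h\in\cU_n$ satisfies $E(R,\Omega_h)\ll R^{1/2+1/(2b)+\varepsilon}$ for all $\varepsilon>0$.
\item If \eqref{eq:vojta} holds and $n\geq2k_0$, then $\Omega_h$ satisfies Hardy's bound \eqref{eq:hardy} for almost every $h\in\cU_n$.
\item If \eqref{eq:vojta} holds, then every $C^\infty$ neighbourhood of the unit disc contains an oval that is symmetric about the origin, is bounded by an algebraic curve of degree at most $4k_0+2$, and satisfies \eqref{eq:hardy}.
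\end{enumerate}
\end{theorem}

\begin{proof}
The boundary is parametrized by $h(\theta)(\cos\theta,\sin\theta)+h'(\theta)(-\sin\theta,\cos\theta)$. Both coordinates are trigonometric polynomials of degree at most $n+1$, so the substitution $t=\tan(\theta/2)$ gives the first assertion.

For (i) and (ii), take $k=2b+1$ and $k=k_0$ respectively. Write $h=h_0+f$, with $f\in\cT_k$ and $h_0$ in a complementary subspace. Apply Theorem \ref{thm:uncond} or Theorem \ref{thm:main} for each $h_0$, and use Fubini's theorem. For (iii), apply Theorem \ref{thm:main} with $h_0=1$ and $k=k_0$, and note that the elements of $\cT_k$ have period $\pi$.
\end{proof}

\end{document}
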